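\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Superrigidity for smooth actions]{Superrigidity for smooth actions of uniform lattices in $\SL(n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a uniform lattice in $\SL(n,\R)$, $n\ge5$. We show that every smooth action of $\Gamma$ on a closed manifold of dimension less than $2n-2$ agrees, on a subgroup of finite index, with a smooth action of $\SL(n,\R)$. The bound is optimal. In dimension $n$, where we also treat $n=4$, this proves the Fisher--Melnick conjecture for uniform lattices.

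Superrigidity for a Levi factor and measure rigidity produce a second, measurable action of $\SL(n,\R)$ on the suspension space. We show that its orbits are compact smooth manifolds, and that they deform in families large enough to sweep out the whole space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Margulis' superrigidity theorem, a linear representation of a higher-rank lattice comes from the ambient Lie group, up to a compact error. The Zimmer program asks how much of this survives when the target is the diffeomorphism group of a closed manifold $M$.

Let $\Gamma$ be a lattice in $G=\SL(n,\R)$, $n\ge3$. If $\dim M<n-1$, every action is finite, by the work of Brown, Fisher and Hurtado beginning with \cite{BFH}. If $\dim M=n-1$, every infinite action is virtually the projective action on $\R\mathbb P^{n-1}$ or $S^{n-1}$, by Brown, Rodriguez Hertz and Wang \cite{BRHW3}. From dimension $n$ on, actions come in infinite-dimensional families. Indeed, if $Q$ is the stabilizer of a line, any flow on a closed manifold $N$ defines an action of $Q$ through a homomorphism $Q\to\R$, and hence an action of $G$ on $G\times_QN$ \cite{Stu}. The expected answer in dimension $n$ is as follows.

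\begin{conjecture}[Fisher--Melnick {\cite[Conjecture 3.6]{FMe}}]\label{C:FM}
Up to finite index, an infinite action of $\Gamma$ on a closed $n$-manifold either extends to $G$ or its universal cover, or is obtained by surgery from linear actions on tori. In the second case $\Gamma$ is commensurable with a conjugate of $\SL(n,\Z)$.
\end{conjecture}

Rodriguez Hertz and Wang \cite{RHW} recently proved this for real-analytic actions, using a superrigidity theorem for analytic germs. For smooth actions on $n$-manifolds, Brown and Lee \cite{BL} showed that positive entropy forces $\Gamma$ to be commensurable with a conjugate of $\SL(n,\Z)$. In all dimensions, Lee and Miller \cite{LM} showed that a smooth action with an invariant probability measure and a measurable invariant metric is isometric.

We treat $C^\infty$ actions of uniform lattices, in about twice the range of dimensions of the conjecture. Put $d(n)=2n-2$ for $n\ge5$, and $d(4)=5$. This is the least dimension of a manifold on which $\SU(n)$ acts nontrivially.

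\begin{theorem}\label{T:main}
Let $n\ge4$, let $\Gamma$ be a uniform lattice in $G=\SL(n,\R)$, and let $M$ be a closed connected manifold with $\dim M<d(n)$. For every action $\alpha:\Gamma\to\Diff^\infty(M)$ there is a $C^\infty$ action $\rho$ of $G$ on $M$ such that $\alpha=\rho$ on a finite-index subgroup of $\Gamma$.
\end{theorem}

In particular, Conjecture \ref{C:FM} holds for $C^\infty$ actions of uniform lattices when $n\ge4$. Most of the work goes into actions without an invariant measure. For these, measurable projective factors were found in \cite{BRHW1}, following Nevo and Zimmer \cite{NZ}. We obtain a smooth factor defined on all of $M$.

\begin{theorem}\label{T:factor}
In the setting of Theorem \ref{T:main}, suppose that $\alpha$ preserves no probability measure. Then there are a proper parabolic subgroup $Q$, a closed $Q$-manifold $N$ on which the unipotent radical of $Q$ acts trivially, and a $C^\infty$ diffeomorphism $M\cong G\times_QN$ that is equivariant under a finite-index subgroup of $\Gamma$. The resulting fibration $M\to G/Q$ is $\Gamma$-equivariant.
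\end{theorem}

\begin{remark}
(1) Theorem \ref{T:main} fails in dimension $d(n)$. Some uniform lattices have dense image in $\SU(n)$, and so act isometrically on $\mathbb{CP}^{n-1}$, or on $S^5$ if $n=4$. A virtual extension to $G$ would be equicontinuous, hence trivial.

(2) Our proof does not cover nonuniform lattices, the case $n=3$, or actions of finite regularity.
\end{remark}

\subsection{Outline of new arguments}
We start from the method that An, Brown and Zhang \cite{ABZ} introduced to bound $\dim M$ from below. Take a measure $\mu$ on the suspension space that is invariant under a minimal parabolic subgroup. They apply cocycle superrigidity to a Levi factor of the stabilizer of $\mu$, and measure rigidity to one-dimensional coarse Lyapunov subspaces. We use the same two tools to construct an action.

\subsubsection{A second action}
For each root group that does not preserve $\mu$, the method gives a flow that does, and that covers the root group on $G/\Gamma$. These flows generate a second action of $G$ (Proposition \ref{P:second}). The use of Steinberg relations here is modeled on Damjanovi\'c and Katok \cite{DK}.

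\subsubsection{Compactness and smoothness}
The orbits of the second action are finite covers of $G/\Gamma$ (Proposition \ref{P:finite}). This is a relative of Zimmer's discrete spectrum theorem for Kazhdan groups. A spectral gap then shows that the orbit maps have Taylor expansions with very small exceptional sets, and that they are smooth (Proposition \ref{P:smooth}). Equivariant maps were obtained from parabolic-invariant measures in \cite{BRHW3}. The new difficulty is that our orbit maps have directions that no element of the Cartan subgroup contracts.

\subsubsection{Stability}
The manifold $N$ may contain wandering points, which no invariant measure detects. We reach them by an infinite-dimensional version of the stability arguments of Thurston \cite{Th} and Stowe \cite{Sto} (Proposition \ref{P:deform}).

\section{Preliminaries}

Throughout, $n,G,\Gamma,M,\alpha$ are as in Theorem \ref{T:main}, and $d=\dim M$. Smooth means $C^\infty$.

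\subsection{Subgroups and lattices}
Let $A$ be the positive diagonal group and $P$ the upper triangular group. The root $\beta=\varepsilon_i-\varepsilon_j$ has root group $U_\beta$, with elements $u_\beta(s)=u_{ij}(s)=1+sE_{ij}$. For a proper parabolic subgroup $Q\supset P$, let $U$ be its unipotent radical, $\bar U$ the opposite radical, and $\Sigma^Q$ the set of roots of $\bar U$. Let $Q^\sharp$ be generated by the root groups in $Q$. The identity component of $Q$ is $Q^0=AQ^\sharp$. Write $Z=G/\Gamma$, with Haar probability measure $\vol$. We use the following facts.

\begin{itemize}
\item[(M)] (Margulis \cite{Mar}; see also \cite[\S2.3]{BFH}.) Suppose $\Gamma$ has dense image in a compact Lie group that acts effectively and transitively in dimension less than $d(n)$. Then that group is finite. A real representation of $\Gamma$ of dimension less than $d(n)$ is virtually trivial, or virtually the sum of a trivial one and the standard one or its dual. Finally, $H^1(\Gamma,W)=0$ for every finite-dimensional $W$.
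\item[(H)] (Equidistribution of horospheres \cite[\S2.4]{KM}.) The action of $U$ on $Z$ is uniquely ergodic and minimal. There is $C$ such that, for all small $r$ and all $z$, the set $\{uz:u\in U,\ \|u\|\le r^{-C}\}$ is $r$-dense.
\item[(S)] (Steinberg; see \cite[\S9]{Mi}.) Let $\psi_\beta^s$ be continuous one-parameter subgroups of a topological group that satisfy the commutator relations of the $u_\beta(s)$ for all pairs of non-opposite roots. Suppose that for one root $\gamma$ the subgroups $\psi_{\pm\gamma}$ come from a homomorphism of $\SL(2,\R)$. Then $u_\beta(s)\mapsto\psi^s_\beta$ extends to a continuous homomorphism of $G$. Indeed, the remaining relations are the Steinberg symbols, which can be written using $\pm\gamma$ only.
\end{itemize}

\begin{lemma}\label{L:const}
If $U$ acts unipotently on a finite-dimensional space $W$, then every continuous $U$-equivariant map from $Z$ to $W$ or to $\mathbb P(W)$ is constant. A continuous $U$-equivariant map $Z\to G/Q$ has constant value $eQ$.
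\end{lemma}

\begin{proof}
Recurrent points of a unipotent transformation are fixed. By Poincar\'e recurrence the map is $U$-invariant, hence constant. The only $U$-fixed point of $G/Q$ is $eQ$.
\end{proof}

\subsection{Unitary representations}\label{S:unitary}
Let $m\ge3$. By Moore's theorem, a vector fixed by an unbounded subgroup of $\SL(m,\R)$ is fixed by the whole group. For representations without fixed vectors we have two uniform estimates \cite[Ch.~V]{HT}. First, matrix coefficients of $\SO(m)$-fixed unit vectors are at most $C\|g\|^{-c}$. Second, the restriction to a block $\SL(2,\R)$ is tempered. We can therefore fix a compactly supported symmetric probability measure $\fm$ on the upper left $\SL(2,\R)$ that acts with norm at most $e^{-1}$ in all such representations.

For a continuous action of a Kazhdan group on a compact metric space, the ergodic invariant probability measures form a compact set \cite{GW}. We also use Furstenberg's lemma: an $\SL(m,\R)$-invariant probability measure on the projective space of a finite-dimensional representation is carried by fixed points.

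\subsection{Suspension space}
Let $X=(G\times M)/\Gamma$ be the suspension, with its $G$-action and projection $p:X\to Z$. Let $E=\ker Dp$. We embed $X$ in a Euclidean space and fix an $\SO(n)$-invariant Riemannian metric on $X$. Measures are probability measures unless stated otherwise, and $\mu_z$ denotes the conditional measure of $\mu$ on $p^{-1}(z)$.

An $A$-invariant measure has fiberwise Lyapunov functionals. Grouping those that are positively proportional to $\lambda$ gives a subspace $E^{[\lambda]}\subset E$, tangent to a fiberwise coarse Lyapunov manifold $W_F^{[\lambda]}$. For a root $\beta$, put $W^{[\beta]}(x)=U_\beta W_F^{[\beta]}(x)$.

\begin{itemize}
\item[(Z)] (Cocycle superrigidity \cite[Theorem 1.4]{FM1}.) Let $L\cong\SL(m,\R)$, $m\ge3$, be a subgroup of $G$ that preserves an ergodic measure. Then there are measurable frames $\mathsf f_x:\R^d\to E(x)$ with
$D_x\ell\circ\mathsf f_x=\mathsf f_{\ell x}\circ\pi(\ell)\tau(\ell,x)$.
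Here $\pi$ is a representation of $L$, and $\tau$ takes values in a compact group that centralizes $\pi(L)$.
\item[(N)] (Linearization \cite[Theorem 2.5]{KaS}.) Suppose $a\in A$ contracts an invariant family of such Pesin manifolds with a single exponent. Then they have unique measurable smooth parametrizations $\Theta_x$ by their tangent spaces, with $\Theta_x(0)=x$ and $D_0\Theta_x=\mathrm{id}$, in which $a$ is linear. Measure-preserving elements that commute with $a$ and preserve the family are also linear. Transition maps within a leaf are affine.
\item[(E)] (Fiberwise Ledrappier--Young theory and the product formula \cite{BRHW2}.) If the leafwise measures on $W_F^{[\lambda]}$ are atomic whenever $\lambda(a)\ne0$, then the relative entropy $h_\mu(a\mid Z)$ vanishes. If $h_\mu(a\mid Z)=0$, a conull set meets each fiberwise stable manifold of $a$ at most once.
\end{itemize}

\begin{theorem}\label{T:input}
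Let $\mu$ be an ergodic $P$-invariant measure on $X$ with stabilizer $Q\ne G$, and let $\beta\in\Sigma^Q$.
\begin{enumerate}
\item \cite[Proposition 5.1]{BRHW1} We have $E^{[\beta]}\neq0$.
\item \cite[Proposition 5.8 and Lemma 5.1]{ABZ} Suppose $\dim E^{[\beta]}=1$. Then the leafwise measures on $W^{[\beta]}$ of the $\ker\beta$-ergodic components of $\mu$ are in the Lebesgue class of embedded $C^1$ curves. These curves are transverse to the $U_\beta$-orbits and are not contained in fibers of $p$.
\end{enumerate}
\end{theorem}

\section{Parabolic-invariant measures and a second action}\label{S:second}

In this section $\mu$ is an ergodic $P$-invariant measure with stabilizer $Q\ne G$. It projects to $\vol$ by (H). By the Mautner phenomenon it is ergodic under the full diagonal group.

Theorem \ref{T:input} gives $\dim G/Q\le d$. We say that $\mu$ has \emph{type I} if equality holds, and then put $A_0=A$. Otherwise $\mu$ has \emph{type II}. Non-maximal parabolic subgroups have codimension at least $2n-3$, and so do the stabilizers of $l$-planes with $3\le l\le n-3$. So in type II we may assume, after an outer automorphism, that
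\[
Q=\mathrm{Stab}(\R^l),\qquad l\in\{1,2\},\qquad m:=n-l\ge3,\qquad 0<k:=d-lm<m,
\]
with $k=1$ if $l=2$. In this case let $L\cong\SL(m,\R)$ be the lower right block, let $D$ be its centralizer in $G$, and put
\[
H=LU,\qquad V=\mathrm{Lie}(\bar U)=\mathrm{Hom}(\R^l,\R^m),\qquad A_0=A\cap Q^\sharp .
\]
Thus $H$ is the stabilizer of $e_1,\dots,e_l$, and $Q=DH$.

In both types, roots $\beta\ne\pm\gamma$ have linearly independent restrictions to $A_0$. To see this in type II, write functionals with coefficient sum zero. A nonzero functional vanishing on $A_0$ has $m\ge3$ coefficients of one sign, whereas a combination of two roots has at most two.

\begin{proposition}\label{P:second}
We have $h_\mu(a\mid Z)=0$ for $a\in A_0$. There is a measurable $\mu$-preserving action $g\mapsto\hat g$ of $G$ on $X$, covering the action on $Z$, such that:
\begin{enumerate}
\item $\hat q=q$ for $q\in Q^\sharp$, and $a\hat ga^{-1}=\widehat{aga^{-1}}$ for $a\in A$ and $g\in G$;
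\item for $\beta\in\Sigma^Q$ we have $\widehat{u_\beta(s)}x=u_\beta(s)\Theta_x(sv_\beta(x))$, where $\Theta_x$ linearizes $W_F^{[\beta]}(x)$ and $0\ne v_\beta(x)\in E^{[\beta]}(x)$.
\end{enumerate}
In type I the measures $\mu_z$ are finitely supported, and $\hat q=q$ for all $q\in Q^0$.
\end{proposition}

We first determine the exponents, following \cite[Proposition 4.1]{ABZ}.

\begin{lemma}\label{L:levi}
We have $\dim E^{[\beta]}=1$ for $\beta\in\Sigma^Q$. In type II, the fiberwise exponents are the roots in $\Sigma^Q$ and $k$ functionals that vanish on $A_0$. Moreover $\pi\cong V\oplus\R^k$ for almost every $L$-ergodic component.
\end{lemma}

\begin{proof}
Type I is a dimension count. In type II, the restrictions of the exponents to $A\cap L$ are the weights of $\pi$. Each $\beta=\varepsilon_j-\varepsilon_i\in\Sigma^Q$ contributes an exponent $c_\beta\beta$ with $c_\beta>0$, and hence a weight $c_\beta\varepsilon_j$. The weights that are not positive multiples of some $\varepsilon_j$ form a Weyl-invariant set with at most $k<m$ elements, so they vanish. Hence $\pi$ is a sum of standard and trivial representations. Counting dimensions, there are $l$ standard ones, and $c_\beta=1$. If $l=2$, the one remaining exponent is fixed by the Weyl group of the block $\SL(2,\R)\subset Q$. So it vanishes on $A_0$.
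\end{proof}

\begin{proof}[Proof of Proposition \ref{P:second}]
Fix $\beta\in\Sigma^Q$. We first check that conditioning on $\ker\beta$-ergodic components does not change the leafwise measures on $W^{[\beta]}$. In type II, $\ker\beta$-invariant functions are $L$-invariant by Moore's theorem. In type I some element of $A$ has only negative fiberwise exponents, so the $\mu_z$ are finitely supported \cite{RW}. Then $\ker\beta$ has finitely many ergodic components, and the connected group $A$ fixes each of them. In both cases $\ker\beta$-invariant functions are invariant under an element that contracts $W^{[\beta]}$. So they are constant on its leaves.

Use the coordinates $(s,v)\mapsto u_\beta(s)\Theta_x(v)$ on $W^{[\beta]}(x)$, in which $A$ acts linearly. The set of $x$ at which the curve of Theorem \ref{T:input} is tangent to the fiber is null or conull, and it is not conull. So the tangent line is spanned by a vector $(1,v_\beta(x))$, and $v_\beta(x)\ne0$ by transversality. Taking $v_\beta(x)$ as unit vector, each $a\in A$ acts by the homothety $e^{\beta(a)}$.

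The leafwise measure, up to scalars, is now a random measure on $\R^2$ whose law is invariant under homotheties. By Lebesgue differentiation, its magnifications converge almost surely to Lebesgue measure on the diagonal. It therefore equals that measure. Hence
\[
\psi_\beta^s(x)=u_\beta(s)\Theta_x(sv_\beta(x))
\]
is the unique lift of $u_\beta(s)$ along these curves. It is a $\mu$-preserving flow, and $a\psi^s_\beta a^{-1}=\psi_\beta^{e^{\beta(a)}s}$. Also, the leafwise measures on $W_F^{[\beta]}$ are atomic. By Lemma \ref{L:levi} and (E), $h_\mu(a\mid Z)=0$ for $a\in A_0$.

For the other roots put $\psi_\beta^s=u_\beta(s)$. Let $w$ be the commutator relator of two roots $\beta\neq-\gamma$, evaluated on these flows. It preserves $\mu$ and each fiber. Choose $a\in A_0$ with $\beta(a)<0$ and $\gamma(a)<0$. Then $w(x)$ lies in the fiberwise stable manifold of $x$ for $a$. By (E), $w(x)=x$ almost everywhere. Since $Q\ne P$, (S) gives a continuous homomorphism $G\to\mathrm{Aut}(X,\mu)$. Mackey's point realization theorem makes it a measurable action, and (1) and (2) hold by construction.

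Finally, $a\mapsto\hat a^{-1}a$ is a homomorphism from $A$ to the fiber-preserving automorphisms. In type I these form a group of finite exponent, so the homomorphism is trivial.
\end{proof}

\section{Finiteness of the fiber measures}

In this section we prove the following statement. It applies to almost every ergodic component of the second action in type II. It will also be applied to $G$-invariant measures.

\begin{proposition}\label{P:finite}
Let $g\mapsto\hat g$ be an ergodic measure-preserving action of $G$ on $(X,\mu)$ that covers the action on $Z$. Suppose that $\hat\ell=\ell$ on a block $L\cong\SL(m,\R)$, $m\ge3$. Suppose that $\pi=V\oplus\R^k$, where $V$ is a possibly empty sum of standard representations, and that $h_\mu(a\mid Z)=0$ for $a\in A\cap L$. Then the $\mu_z$ are finitely supported.
\end{proposition}

By Moore's theorem $L$ is ergodic. Let $a=\mathrm{diag}(e,\dots,e,e^{1-m})\in L$. It commutes with the support of $\fm$. On $\R^d$ use the maximum of $\tau$-invariant Euclidean norms on the eigenspaces of $\pi(a)$.

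Put $b(x)=\|\mathsf f_x\|+\|\mathsf f_x^{-1}\|$. For nearby points of a fiber put $\Delta(x,y)=\mathsf f_x^{-1}\exp_x^{-1}y$. For distant points let $\Delta$ be a fixed unit vector. For nearby points and $\ell$ in a compact set,
\begin{equation}\label{E:lin}
\Delta(\ell x,\ell y)=\pi(\ell)\tau(\ell,x)\Delta(x,y)+O\bigl(b(x)^2\dist(x,y)\,|\Delta(x,y)|\bigr).
\end{equation}
The function $\log b$ has bounded increments under such $\ell$. Hence $\fm^{*t}*1_{\{b\le b_0\}}$ vanishes where $\log b>\log b_0+Ct$. The spectral gap gives
\begin{equation}\label{E:tail}
\mu(\log b>t)\ll e^{-ct}.
\end{equation}
Let $\mu_2=\int\mu_z\times\mu_z\,d\vol(z)$.

\begin{lemma}\label{L:pairs}
Let $0<\epsilon<1/4$. For all small $r$, the $L$-ergodic components of $\mu_2$ that give mass at least $1-\epsilon$ to $\{\dist(x,y)\le r^{1-\epsilon}\}$ have total weight at least $r^{d+\epsilon}$.
\end{lemma}

\begin{proof}
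Fix an integer $j_0$ with $\|\pi(\ell)\|e^{-j_0}<1/2$ on the support of $\fm$. Put $T=\lceil(d+1)\log(1/r)\rceil$ and $T'=(j_0+2)T$. Let $\epsilon_1>0$ be small. By \eqref{E:tail} and \cite[Lemma 2]{Man}, there is a partition $\mathcal P$ of finite entropy with $\operatorname{diam}\mathcal P(x)\le\epsilon_1b(x)^{-2}$.

Let $\mathcal Q$ be the join of $\bigvee_{|j|\le T'}a^j\mathcal P$ with a partition of each fiber into $O(r^{-d})$ sets of diameter at most $r$. The first partition has entropy $o(T)$ relative to $Z$. Hence
\[
\mu_{p(x)}(\mathcal Q(x))\ge r^{d+\epsilon/2}
\]
with probability tending to $1$. Let $g_0=e,g_1,\dots$ be the $\fm$-random walk. By \eqref{E:tail}, with probability tending to $1$ we also have $b(a^jg_ix)\le r^{-\epsilon/4}$ for all $|j|\le T'$ and $i\le T$. Assume this, and let $y\in\mathcal Q(x)$.

The vectors $\Delta_j=\Delta(a^jx,a^jy)$, $|j|\le T'$, have norm at most $1$. They follow the linear dynamics up to a relative error $O(\epsilon_1)$. If the expanding component realizes the norm at some time, it does so at all later times and grows by a factor of at least $e^{1/2}$ per step. Until then, the norm grows by a factor of at most $1+C\epsilon_1$ per step. The same holds backwards, so
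\[
|\Delta_j|\le(1+C\epsilon_1)^{|j|}|\Delta_0|+e^{-(T'-|j|)/2}.
\]
Put $M_i=\max_{|j|\le j_0(T-i)}|\Delta(a^jg_ix,a^jg_iy)|$. If $\epsilon_1$ is small enough, then $M_0\le r^{1-\epsilon/2}$.

Suppose $M_i\le2r^{1-\epsilon/2}$. The errors in \eqref{E:lin} are then at most $r^{1/2}M_i$. By hyperbolicity of $a$ on $V$, the $V$-components at times $|j|\le j_0(T-i-1)$ are at most $(e^{-j_0}+Cr^{1/2})M_i$. The next step of the walk commutes with $a$ and is isometric on $\R^k$. Hence $M_{i+1}\le(1+r^{1/2})M_i$. By induction $M_T\le2r^{1-\epsilon/2}$, so $\dist(g_Tx,g_Ty)\le r^{1-\epsilon}$.

Let $\phi$ be the indicator function of $\{\dist\le r^{1-\epsilon}\}$. We have shown that $\fm^{*T}*\phi\ge1-\epsilon/2$ on a set of $\mu_2$-measure at least $\frac12r^{d+\epsilon/2}$. This function is within $e^{-T}\le r^{d+1}$, in $L^2(\mu_2)$, of the projection of $\phi$ to the invariant functions. The lemma follows from Chebyshev's inequality.
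\end{proof}

\begin{proof}[Proof of Proposition \ref{P:finite}]
The action $\hat g$ is induced from an ergodic $\Gamma$-space $\Omega$. Let $K/K_0$ be its Kronecker factor, where the compact group $K$ acts effectively and $\Gamma$ has dense image in $K$.

\textbf{Step 1: $\Omega=K/K_0$.}
By Moore's theorem, $L$-invariant functions for $\mu_2$ come from $\Gamma$-invariant functions on $\Omega^2$. These factor through $(K/K_0)^2$. So in almost every ergodic component of $\mu_2$, the points $x$ and $y$ are drawn independently from the fibers of $\mu$ over their images in $G\times_\Gamma K/K_0$. Take a component given by Lemma \ref{L:pairs}, and draw a second point $x'$ from the fiber of $x$. Then $\dist(x,x')\le2r^{1-\epsilon}$ with probability at least $1-2\epsilon$. The law of $(x,x')$ does not depend on $r$ or $\epsilon$, so $x=x'$ almost surely.

\textbf{Step 2: a doubling property.}
Let $\iota:G\times_\Gamma K\to X$ be the factor map. Its source is $L$-ergodic and has a commuting right action of $K$. Put $\Delta_\kappa(x)=\Delta(\iota x,\iota(x\kappa))$, and let $\delta(\kappa)$ be the least median of $|\Delta_\kappa|$. The function $\delta$ is bounded, and $\delta(\kappa)\to0$ exactly when $\kappa\to K_0$. We claim that
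\begin{equation}\label{E:double}
\delta(\kappa^2)/\delta(\kappa)\to2\qquad\text{as }\kappa\to e,\ \kappa\notin K_0.
\end{equation}

Let $\kappa_i\to e$ outside $K_0$. The vectors $\Delta_i=\Delta_{\kappa_i}$ are nonzero and tend to $0$ in measure. So the relative error in \eqref{E:lin} tends to $0$ in measure. Write $\Delta_i=(\Delta_i^V,\Delta_i^0)$. Average the law of $[\Delta_i^V:|\Delta_i^0|]\in\mathbb P(V\oplus\R)$ over the compact group containing the values of $\tau$. Every limit of these laws is $L$-invariant. By Furstenberg's lemma, $|\Delta^V_i|/|\Delta_i|\to0$ in measure.

It follows that the functions $\arctan\log(|\Delta_i|/\delta(\kappa_i))$ are asymptotically invariant. They have median $0$, so they tend to $0$ in measure by property (T). Likewise, the $\Delta^0_i/|\Delta_i|$ are asymptotically invariant in the unitary representation on $\R^k$-valued functions twisted by $\tau$. By ergodicity, the fixed vectors of this representation form a space of dimension at most $k$. Along a subsequence, $\Delta_i/\delta(\kappa_i)$ therefore converges in measure to a function $\xi$ with $|\xi|=1$.

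The action of $K$ is continuous in measure. So $\Delta_i(x\kappa_i)/\delta(\kappa_i)\to\xi(x)$ as well, and the frames at $\iota x$ and $\iota(x\kappa_i)$ become close. Hence $\Delta_{\kappa_i^2}/\delta(\kappa_i)\to2\xi$ in measure. This proves \eqref{E:double}.

\textbf{Step 3: conclusion.}
By \eqref{E:double}, every subgroup contained in a small neighborhood of $e$ lies in $K_0$. If it is normal, it is trivial. By the Peter--Weyl theorem, $K$ is a Lie group.

Iterating \eqref{E:double} along one-parameter subgroups transverse to $K_0$ gives $\delta(\kappa)\gg_\epsilon\dist(\kappa,K_0)^{1+\epsilon}$. The ergodic components of $\mu_2$ are the laws of $(\iota x,\iota(x\kappa))$, with $\kappa$ Haar distributed. By Lemma \ref{L:pairs}, the set $\{\delta\le Cr^{1-\epsilon}\}$ has Haar measure at least $r^{d+\epsilon}$. Letting $r\to0$ and then $\epsilon\to0$ gives $\dim K/K_0\le d$. By (M), $K$ is finite.
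\end{proof}

\section{Smoothness of the orbit maps}

We return to the setting of Section \ref{S:second}, and write $o_x(g)=\hat gx$. Then
\begin{equation}\label{E:orbit}
o_x(gg')=o_{\hat g'x}(g),\qquad o_{qx}(qgq^{-1})=q\,o_x(g)\quad(q\in Q^0).
\end{equation}
By Propositions \ref{P:second} and \ref{P:finite}, for almost every $x$ the map $o_x$ descends to a $Q^\sharp$-equivariant measurable map $\sigma:Z'\to X$ over $Z$. Here $Z'=G/\Gamma'$ is a finite cover of $Z$.

\begin{proposition}\label{P:smooth}
For almost every $x$, the map $\sigma$ agrees almost everywhere with a smooth map.
\end{proposition}

\subsection{Approximate jets}
Call a measurable map \emph{Lusin smooth} if, for every $K$, it agrees with $C^K$ maps off sets of arbitrarily small measure. Such a map has jets of all orders almost everywhere.

\begin{lemma}\label{L:lusin}
Let $f$ be a measurable map on an open subset of $\R^N$. If $f$ is smooth along almost every line parallel to a coordinate axis, then $f$ is Lusin smooth.
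\end{lemma}

\begin{proof}
Up to a null set, the domain is a countable union of sets $F$ such that $f$ has uniformly bounded $C^{K+1}$ norm on the coordinate segments of a fixed length through points of $F$. Let $v$ be a density point of $F$, and consider the cube of side $t$ around $v$.

By Fubini's theorem we can choose $K+1$ nodes in each coordinate, spaced $\gg t$ apart, with the following property. For all $w$ outside a fraction $o(1)$ of the cube, every point whose coordinates are nodes or the corresponding coordinates of $w$ lies in $F$. Let $I_i$ be Lagrange interpolation in the $i$-th variable, and put $P_t=I_1\cdots I_Nf$. For such $w$,
\[
f(w)-P_t(w)=\sum_iI_1\cdots I_{i-1}(1-I_i)f(w)=O(t^{K+1}).
\]
So $P_t-P_{t/2}=O(t^{K+1})$ on half of the smaller cube, and hence on the whole cube. Summing over dyadic $t$, we find a polynomial $P_0$ with $f(w)-P_0(w)=O(|w-v|^K)$ on a set of density $1$ at $v$. By Liu and Tai \cite{LT}, having such an expansion at almost every point is equivalent to the Lusin property of order $K$.
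\end{proof}

Suppose $o_x$ is Lusin smooth on a subgroup $N\subset G$ for almost every $x$. By \eqref{E:orbit} it has a $K$-jet at $e$ for almost every $x$. Represent the jet as $J_x(g)=\exp_xP_x(\log g)$, with $P_x$ a polynomial of degree at most $K$. Put $|J_x|=1+\max_{1\le j\le K}\|D^jP_x(0)\|^{1/j}$ and $|g|=\|\log g\|$. For $q$ in a compact subset of $Q^0$ that normalizes $N$, \eqref{E:orbit} gives
\begin{equation}\label{E:jet}
|J_{qx}|\asymp_K|J_x|,\qquad
\dist\bigl(qJ_x(g),J_{qx}(qgq^{-1})\bigr)\ll_K(|J_x|\,|g|)^{K+1}.
\end{equation}
Thus $\log|J_x|$ has bounded increments. By Birkhoff's theorem and recurrence, it grows sublinearly along almost every orbit, and along almost every path of a compactly supported random walk.

\begin{lemma}\label{L:plaque}
For almost every $x$, the restriction of $o_x$ to $\bar U$ agrees almost everywhere with a smooth map.
\end{lemma}

\begin{proof}
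Filter $\bar U$ by normal subgroups, adding one root group at a time. Suppose the statement holds for $N'$, and let $N=U_\beta N'$. In the coordinates $u_\beta(s)w$, $w\in N'$, the map $o_x$ is smooth along almost every coordinate line. So it is Lusin smooth on $N$.

Choose $a\in A$ that contracts $\bar U$. On a fixed ball of $N$ put
\[
\phi_t(g)=a^{-t}J_{a^tx}(a^tga^{-t}).
\]
By \eqref{E:jet}, $\|\phi_{t+1}-\phi_t\|_{C^0}\ll e^{(C-cK)t}$. Also $\|\phi_t\|_{C^j}\ll e^{C_jt}$. The constants $c,C,C_j$ do not depend on $K$. By interpolation, $\phi_t$ converges in $C^j$ when $K$ is large in terms of $j$.

Fix $g$ and put $g_t=a^tga^{-t}$. By the Lusin property, $\dist(o_y(g_t),J_y(g_t))\le|g_t|^K$ for $y$ in a set whose measure tends to $1$. Taking $y=a^tx$ shows that $\phi_t(g)\to o_x(g)$ in probability.
\end{proof}

\subsection{Proof of Proposition \ref{P:smooth}}
In type I, the map $o_x(q\bar u)=q\,o_x(\bar u)$ is smooth on the open set $Q^0\bar U$. Since $U$ is minimal on $Z'$, the map $\sigma$ is smooth everywhere.

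In type II the directions of $D$ are missing. The map $gH\mapsto g\,o_x(g^{-1})$ is defined on $G/H$, which is the space of $l$-frames in $\R^n$. For $i\le l<j$, the curve $gu_{ji}(s)H$ moves the $i$-th vector along a line with direction $ge_j$. So for almost every basis of $\R^n$, this map is smooth along almost every coordinate line. By Lemma \ref{L:lusin}, $o_x$ is Lusin smooth on $G$. We now improve the size of the exceptional sets.

\begin{lemma}\label{L:L1}
For almost every $x$ and every $N\in\mathbb N$, there is a smooth map $J$ near $e\in G$ with
\[
\int_{|g|\le r}\dist(o_x(g),J(g))\,dg\ll r^N\qquad(r\to0).
\]
\end{lemma}

\begin{proof}
We use jets of a large order $K$. For $c\in D$ with $|c|\le r$, put
\[
e_r(x,c)=\operatorname*{ess\,sup}_{\bar u\in\bar U,\ |\bar u|\le r}\dist\bigl(o_x(\bar uc),J_x(\bar uc)\bigr).
\]
Choose $a_0\in A$ central in $DL$ such that $q=a_0\ell$ contracts $\bar U$ for all $\ell$ in the support of $\fm$. Such a $q$ commutes with $c$. By \eqref{E:orbit} and \eqref{E:jet},
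\begin{equation}\label{E:rec}
e_r(x,c)\le C_0\,e_r(qx,c)+C_K(|J_x|r)^{K+1},
\end{equation}
where $C_0$ does not depend on $K$.

There are sets $F$ of measure arbitrarily close to $1$ on which $|J_x|$ is bounded and the following holds uniformly for small $r$. We have $\dist(o_x,J_x)\le r^K$ on all but a small fixed fraction of the $r$-ball in $G$. By Lemma \ref{L:plaque}, we may also require this on the whole $r$-ball in $\bar U$. Suppose that $x$ and $\hat cx$ lie in $F$. Then $J_x(gc)$ and $J_{\hat cx}(g)$ differ by $O(r^K)$ on half of the $r$-ball in $G$. Both are polynomial up to $O(r^K)$, so the same holds on the whole ball. Hence
\begin{equation}\label{E:F}
e_r(x,c)\ll r^K\qquad(x\in F_c:=F\cap\hat c^{-1}F).
\end{equation}

Let $F'$ be the union of the $L$-ergodic components in which $F$ has measure at least $3/4$. These components are $\hat c$-invariant by Moore's theorem, so $F_c$ has measure at least $1/2$ in each. By the spectral gap,
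\[
\mu\{x:\ a_0^Tx\in F',\ (\fm^{*T}*1_{F_c})(a_0^Tx)<1/4\}\le16e^{-2T}.
\]
Apply Fubini's theorem and the Borel--Cantelli lemma. For almost every $x$ and all large $T$, the set of $c$ in a fixed small ball of $D$ for which this event occurs has measure at most $e^{-T}$.

By Birkhoff's theorem, for almost every $x\in F'$ and all small $r$, there is $T$ between $N\log(1/r)$ and $2N\log(1/r)$ with $a_0^Tx\in F'$. Consider the walk from $x$ with steps $a_0\ell$, where $\ell$ has law $\fm$. For $c$ outside a set of measure $r^N$, it lies in $F_c$ at time $T$ with probability at least $1/4$. With probability tending to $1$, it satisfies $|J|\le r^{-1/2}$ up to time $T$. Along a path with both properties, \eqref{E:rec} and \eqref{E:F} give
\[
e_r(x,c)\ll TC_0^Tr^{K/2}\le r^N,
\]
provided $K$ is large in terms of $N$. Thus $\int_{|c|\le r}e_r(x,c)\,dc\ll r^N$. Now take $J(h\bar uc)=hJ_x(\bar uc)$ for $h\in H$, and let $\mu(F)\to1$.
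\end{proof}

Fix such an $x$. By (H), any $z\in Z'$ is carried to within $r/2$ of the point corresponding to $x$ by some $u\in U$ with $\|u\|\le r^{-C}$. The elements $u^{\pm1}$ are products of $O(\log(1/r))$ bounded elements of $G$, so they act with $C^j$ norm at most $r^{-C_j}$. On a ball of radius $r^{C'}$ around $z$, approximate $\sigma$ by $u^{-1}\circ J\circ u$. Glue these approximations, as Euclidean-valued maps, by a partition of unity. We obtain smooth maps $\sigma_r$ with
\[
\|\sigma-\sigma_r\|_{L^1}\ll_Nr^{N-C''},\qquad\|\sigma_r\|_{C^j}\ll_{j,N}r^{-C'_j},
\]
where $C''$ and $C'_j$ do not depend on $N$. By interpolation, $\sigma_{2^{-i}}$ converges in $C^j$ once $N$ is large in terms of $j$. This proves Proposition \ref{P:smooth}. \qed

\section{Deformation of invariant sections}

In this section $\mu$ has type II, and $\sigma$ is given by Proposition \ref{P:smooth} for a typical point. We freely replace $\Gamma$ by subgroups of finite index. So $\sigma$ is a smooth $Q^\sharp$-equivariant section of $p$.

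\begin{proposition}\label{P:deform}
For each integer $r\ge1$ there is a $C^r$ family of $H$-equivariant sections $\sigma_y$, for $y$ near $0$ in $\R^k$, with $\sigma_0=\sigma$. The map $(\bar u,z,y)\mapsto\bar u\,\sigma_y(z)$ is a local diffeomorphism at all points with $\bar u=e$.
\end{proposition}

\subsection{The linearized action}
Let $\mathcal E=\sigma^*E$. An element $Y\in\mathfrak g$ defines vector fields on $Z$ and on $X$. Put $\zeta_Y=D\sigma(Y)-Y\circ\sigma$. This is a smooth section of $\mathcal E$. It vanishes for $Y\in\mathrm{Lie}(Q^\sharp)$, and $q\zeta_Y=\zeta_{\Ad(q)Y}$ for $q\in Q^\sharp$.

\begin{lemma}\label{L:frame}
The bundle $\mathcal E$ is trivialized by a $d$-dimensional $H$-invariant space of smooth sections
\[
\E=\{\zeta_Y:Y\in V\}\oplus\E^H.
\]
The group $U$ acts trivially on $\E/\E^H\cong V$.
\end{lemma}

\begin{proof}
The kernel of $Y\mapsto\zeta_Y(z)$ has constant dimension by minimality. It is independent of $z$ by Lemma \ref{L:const}. The root vectors of $V$ are mapped to the vectors $v_\beta$, so the kernel meets $V$ trivially. Thus $V$ and $\mathfrak g$ span subbundles $\mathcal V\subset\mathcal E_1\subset\mathcal E$, and $A_0$ acts on $\mathcal E_1/\mathcal V$ with bounded norm. The group $Q^\sharp$ acts on $\mathcal W=\mathcal E/\mathcal E_1$. By Lemma \ref{L:levi}, the exponents of $A_0$ on $\mathcal W$ vanish for the measure $\vol$.

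\textbf{Step 1: uniform subexponential growth.}
We average in the manner of \cite{BFH} and \cite[Lemma 3.4]{ABZ}. For an $A_0$-invariant measure $\nu$ on $Z$, let $\lambda_\nu(a)$ be the mean top exponent of $a$ on $\mathcal W\oplus\mathcal W^*$. This is a seminorm on $A_0$. Let $U_\gamma\subset Q^\sharp$ and $\gamma(a)=0$. Averaging $\nu$ over $U_\gamma$ and then over $A_0$ does not decrease $\lambda_\nu(a)$, by upper semicontinuity \cite[Lemma 4.2]{BFH}. It retains invariance under any subgroup normalized by $A_0U_\gamma$.

Suppose that $\lambda_\nu\neq0$ for some $\nu$. Choose such a $\nu$ invariant under as many root groups of $U$ as possible. By (H), it is not invariant under all of them. If $U_\gamma$ is missing, then $\lambda_\nu$ vanishes on $\ker\gamma$, since $U$ is abelian. So exactly one root $\gamma=\varepsilon_i-\varepsilon_j$ is missing, and $\lambda_\nu$ is a multiple of $|\gamma|$.

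Take a root $\gamma'=\varepsilon_j-\varepsilon_{j'}$ of $L$. The group $U_{\gamma'}$ normalizes the product $U'$ of the other root groups of $U$. Averaging gives an $A_0U_{\gamma'}U'$-invariant measure $\nu'$ with $\lambda_{\nu'}\ne0$. A measure on $Z$ that is invariant under a connected Borel subgroup of a copy of $\SL(2,\R)$ is invariant under that copy \cite{Mo}. So $\nu'$ is invariant under $U_{-\gamma'}$, and hence under $U_\gamma=[U_{\gamma+\gamma'},U_{-\gamma'}]$. Then $\nu'=\vol$, a contradiction.

Thus $\lambda_\nu=0$ for all $\nu$. It follows that every $a\in A_0$ has uniformly subexponential growth on $\mathcal W$, and so on $\mathcal E/\mathcal V$.

\textbf{Step 2: trivialization of $\mathcal E/\mathcal V$.}
Let $\beta$ be any root, and let $a\in A_0$ satisfy $\beta(a)<0$. Let $\mathsf P^s$ be parallel transport in $\mathcal E/\mathcal V$ along $u_\beta(s)$, for some smooth connection. By Step 1, the holonomy
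\[
\psi_\beta^s=\lim_{t\to\infty}a^{-t}\,\mathsf P^{e^{t\beta(a)}s}\,a^t
\]
converges exponentially fast, together with all its $s$-derivatives. It is the only bundle map over $u_\beta(s)$ whose conjugates by $a^t$ are exponentially close to parallel transport. So it is a flow, and $A_0$ normalizes it in the same way as $U_\beta$. Hence it does not depend on $a$. For roots of $L$ it is the given action.

A commutator relator gives a bundle automorphism over the identity, whose conjugates by a suitable $a^t$ tend to the identity exponentially fast. By Step 1 it is trivial. By (S), $G$ acts continuously on $\mathcal E/\mathcal V$. This bundle is therefore induced from a representation of $\Gamma$ of dimension $k<n$, which we may assume trivial by (M).

We obtain a continuous $G$-invariant frame. It has continuous derivatives of all orders along every root group. By \cite[Theorem 2.1]{KS}, a function on $Z$ is smooth if it has such derivatives along a set of elements that generates $\mathfrak g$. So the frame is smooth.

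\textbf{Step 3: lifting.}
Let $\xi_0$ be a smooth lift to $\mathcal E$ of a member of this frame. Call a diagonal element $a\in A\cap L$ hyperbolic if it has no eigenvalue $1$ on $V$. Then $1-a$ is invertible on continuous sections of $\mathcal V$. So there is a unique continuous $a$-invariant lift $\xi=\xi_0+w$. By uniqueness, $\xi$ is invariant under $A\cap L$, and then under the centralizers in $L$ of all hyperbolic elements. These centralizers generate $L$.

Let $w_\beta$ be the coefficient of $w$ along the root $\beta\in\Sigma^Q$. For $a\in A\cap L\cap\ker\beta$, the function $\eta=w_\beta-w_\beta\circ a$ is smooth. If $\gamma(a)<0$, then
\[
w_\beta(u_\gamma(s)z)-w_\beta(z)=\sum_{t\ge0}\bigl[\eta(u_\gamma(e^{t\gamma(a)}s)a^tz)-\eta(a^tz)\bigr].
\]
So $w_\beta$ has continuous derivatives of all orders along $U_\gamma$. Since $m\ge3$, these root groups generate $G$. By \cite{KS}, $\xi$ is smooth.

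Finally, let $u\in U_\gamma\subset U$. Then $a^t(u\xi-\xi)\to0$ whenever $a\in A\cap L$ and $\gamma(a)<0$. The restriction of $\gamma$ to $A\cap L$ is some $-\varepsilon_j$, and no weight of $V\oplus\R^k$ is a positive multiple of it. Hence $u\xi=\xi$. Let $\E^H$ be the span of the $k$ sections $\xi$. By ergodicity it contains all continuous $L$-invariant sections, and in particular $\zeta_Y$ for $Y\in\mathrm{Lie}(Q)$. The lemma follows.
\end{proof}

\subsection{Two linear lemmas}
Let $\Lambda=H(\Z[1/2])$. It is dense in $H$. It is a lattice in $H(\R)\times H(\mathbb Q_2)$, so it has property (T) and is finitely generated. It acts on the Sobolev spaces $\mathcal H^t=W^{t,2}(Z,\E)$ by $(\lambda w)(z)=\lambda\cdot w(\lambda^{-1}z)$. Let $\Pi w$ be the $\E^H$-component of $\int w\,d\vol$, and put $\partial w(\lambda)=\lambda w-w$.

\begin{lemma}\label{L:B}
For every integer $s\ge1$, there are a finite generating set $S\subset\Lambda$ and a linear operator $B$ with the following properties. It is bounded from $(\mathcal H^t)^S$ to $\mathcal H^t\cap\ker\Pi$ for all $0<t\le s$, and $B\partial=1-\Pi$.
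\end{lemma}

\begin{proof}
Call a triple $(Y,\phi,a)\in\mathfrak g\times\E^*\times\Lambda$ admissible if $Y\ne0$, $\phi\circ a=\phi$, and $\Ad(a)Y=\theta Y$ with $\theta>1$. Admissibility is preserved under conjugation by $\Lambda$. We claim that for all nonzero $\omega\in\mathfrak g^*$ and $w\in\E$, some admissible triple satisfies $\omega(Y)\phi(w)\ne0$.

Suppose $w\in\E^H$. Take an $L$-invariant $\phi$ with $\phi(w)\ne0$. Every root vector not centralized by $A\cap L$ occurs in a triple with $\phi$. Conjugation does not change $\phi(w)$, and the $\Lambda$-conjugates of these root vectors span $\mathfrak g$.

Now suppose that $w$ has nonzero image $\bar w\in\mathrm{Hom}(\R^l,\R^m)$. Let $\phi$ be an entry of the last row of this matrix. It is fixed by the stabilizer $H_1\subset H$ of the covector $e_n^*$. Every root vector $E_{ij}$ with an index in $\{l+1,\dots,n-1\}$ occurs in a triple with $\phi$. Taking brackets with $\mathrm{Lie}(H_1)$, we see that their $(\Lambda\cap H_1)$-conjugates span $\{Y:e_n^*Y|_{\R^l}=0\}$. After conjugation by $\Lambda\cap L$, we may replace $e_n^*$ by any $\eta$ in a dense subset of $(\R^m)^*$. The covector $\omega$ annihilates $\{Y:\eta Y|_{\R^l}=0\}$ for at most one line of covectors $\eta$. Choose $\eta$ off this line with $\eta\bar w\ne0$. This proves the claim.

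By compactness, finitely many triples suffice. For these, the differential operator $\mathcal Dw=(Y^s\phi(w))_{(Y,\phi,a)}$ has injective symbol. Its kernel consists of the constants, by Moore's theorem. So $\mathcal R=(\mathcal D^*\mathcal D)^{-1}\mathcal D^*$ is a pseudodifferential operator of order $-s$. It has values of mean zero, and $\mathcal R\mathcal Dw=w-\int w$.

Fix a triple. On scalar functions we have $Y^sa^j=\theta^{-js}a^jY^s$. This operator has norm $O(1)$ from $L^2$ to $W^{-s,2}$, and norm $O(\theta^{-js})$ from $W^{s,2}$ to $L^2$. By interpolation, $\sum_{j\ge0}Y^sa^j$ is bounded from $W^{t,2}$ to $W^{t-s,2}$ for $0<t\le s$. Telescoping gives
\[
Y^s\phi(w)=-\sum_{j\ge0}Y^sa^j\phi(\partial w(a)).
\]
Let $S$ contain the elements $a$ of our triples and a hyperbolic element $a_1$. Then
\[
Bc=\mathcal R\Bigl(-\sum_{j\ge0}Y^sa^j\phi(c(a))\Bigr)_{(Y,\phi,a)}+(a_1-1)^{-1}\mathrm{pr}_V\!\int c(a_1)
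\]
has the required properties.
\end{proof}

\begin{lemma}\label{L:H1}
For small $t>0$, every ultrapower $\mathcal H$ of $\mathcal H^t$ satisfies $H^1(\Lambda,\mathcal H)=0$.
\end{lemma}

\begin{proof}
By interpolation, each element of $\Lambda$ acts on scalar functions in $W^{t,2}$ with norm tending to $1$ as $t\to0$. By Fisher and Margulis \cite{FM2}, an action of a Kazhdan group on a Hilbert space has a fixed point if the generators are close enough to being isometries. This treats the submodule of $\E^H$-valued functions.

The quotient module splits as $\bigoplus_{j>l}\mathcal H_j$, according to the rows of $V$. For small $t$, and for each of the finitely many diagonal elements $a$ used below, $1-a$ is invertible on $\mathcal H_j$ when $a_{jj}\ne1$. Let $c$ be a cocycle with values in the quotient, normalized so that $c(a_1)=0$. As in Step 3 above, passing through centralizers of hyperbolic elements shows that $c$ vanishes on $\Lambda\cap L$.

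Write $u_{ij}=u_{ij}(1)$. Let $i\le l$, and let $j,j'>l$ be distinct. A diagonal element of $\Lambda$ with $a_{jj}=1$ and $a_{j'j'}=2$ commutes with $u_{ij}$, so it fixes $c(u_{ij})$. Hence $c(u_{ij})\in\mathcal H_j$. The element $\ell=u_{jj'}^{-1}$ preserves $\mathcal H_j$ and conjugates $u_{ij}$ to $u_{ij}u_{ij'}$. Therefore
\[
u_{ij}\,c(u_{ij'})=(\ell-1)c(u_{ij})\in\mathcal H_{j'}\cap\mathcal H_j=0.
\]
So $c=0$.
\end{proof}

\subsection{Proof of Proposition \ref{P:deform}}
Fix an integer $s>r+\frac12\dim Z$. Use the fiberwise exponential map to identify sections near $\sigma$ with small elements of $\mathcal H^s\subset C^r$. Each $\lambda\in\Lambda$ acts near $0$ by a smooth map
\[
w\mapsto\lambda\star w=\lambda w+R_\lambda(\,\cdot\,,\lambda w),
\]
where $R_\lambda(z,\cdot)$ vanishes to second order at $0$.

The smooth map $w\mapsto B\bigl((\lambda\star w-w)_{\lambda\in S}\bigr)\in\ker\Pi$ has derivative $1-\Pi$ at $0$. By the implicit function theorem, its zeros near $0$ form a smooth family $w_y=y+O(|y|^2)$, $y\in\E^H$. We claim that $w_y$ is fixed by $\Lambda$ for all small $y$.

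Otherwise take $y_i\to0$ for which this fails, and put $c_i(\lambda)=\lambda\star w_{y_i}-w_{y_i}$. Let $t<1$ be as in Lemma \ref{L:H1}. Multiplication by a $C^1$-small function has small norm on $\mathcal H^t$. The mean value formula for $R_\lambda$ therefore gives
\[
\|c_i(\lambda\lambda')-c_i(\lambda)-\lambda c_i(\lambda')\|_t=o(\|c_i(\lambda')\|_t).
\]
Hence the $c_i/\max_{\lambda\in S}\|c_i(\lambda)\|_t$ define a nonzero cocycle $c$ with values in an ultrapower of $\mathcal H^t$. Since $B$ is bounded on $\mathcal H^t$, we have $Bc=0$. By Lemma \ref{L:H1}, $c=\partial w$ for some $w$. Then $w-\Pi w=Bc=0$. So $w\in\E^H$ and $c=0$, a contradiction.

By density of $\Lambda$, the sections $\sigma_y$ defined by $w_y$ are $H$-equivariant. At $(e,z,0)$, the derivative of $\bar u\,\sigma_y(z)$ has image spanned by $D\sigma(T_zZ)$ and the values of $\E$. So it is invertible. \qed

\section{Actions without an invariant measure}

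In this section we prove Theorem \ref{T:factor}. By assumption, no measure on $X$ is $G$-invariant.

We first note a uniqueness statement. If $U$ acts trivially on $N$, then the projection is the only continuous map $f:G\times_QN\to G/Q$ that is equivariant under a uniform lattice. To see this, apply Lemma \ref{L:const} to $g\mapsto gf(g^{-1}y)$ for $y\in N$. Applied to a normal subgroup of finite index, this shows that the last assertion of the theorem follows from the first.

\subsection{Type I}
Suppose that some ergodic $P$-invariant measure has type I. By Proposition \ref{P:smooth}, the formula $gQ^0\mapsto g\,o_x(g^{-1})$ gives a smooth map from $G/Q^0$ to a fiber of $p$. Its derivative at $eQ^0$ sends the root vectors to the vectors $-v_\beta(x)$, so it is invertible. After a translation, we have a smooth map $G/Q^0\to M$ that is equivariant under a finite-index subgroup $\Gamma'$. By minimality it is a local diffeomorphism everywhere, hence a finite covering.

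The space $G/Q^0$ is simply connected, because $Q^0$ contains a block $\SL(2,\R)$. So $M$ is its quotient by a finite group normalized by $\Gamma'$. After shrinking $\Gamma'$, the two groups commute. By the uniqueness statement, the finite group consists of deck transformations of $G/Q^0\to G/Q$. Thus $M=G/Q'$ with $Q^0\subset Q'\subset Q$, and we take $N=Q/Q'$.

\subsection{Type II}
Now suppose that all ergodic $P$-invariant measures have type II. Choose one with $l$ minimal, and use its groups $Q$, $H$ and $L$. The set $\mathcal M$ of ergodic $H$-invariant measures on $X$ is compact, since $H$ has property (T). The group $Q$ acts on $\mathcal M$.

Fix $r\ge1$. Call a measure in $\mathcal M$ \emph{regular} if it is the image of Haar measure under a member of a $C^r$ family as in Proposition \ref{P:deform}, defined on some finite cover of $Z$. The regular measures form a $Q$-invariant set, since $D$ normalizes $H$ and $\bar U$.

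\begin{lemma}\label{L:open}
Each such family gives an open subset of $\mathcal M$, and every measure in $\mathcal M$ is regular.
\end{lemma}

\begin{proof}
Let $\nu_i\to\sigma_*\vol$ in $\mathcal M$. Lift to a finite normal cover, pass to a subsequence, and apply a deck transformation. We may then assume that the $\sigma_y$ are sections. The map $(\bar u,z,y)\mapsto\bar u\sigma_y(z)$ gives coordinates near $\sigma(Z)$, in which $\ell\in L$ acts by $(\ell\bar u\ell^{-1},\ell z,y)$.

If $\nu_i$ is not in the family, it gives measure zero to $\{\bar u=e\}$, by ergodicity and (H). If this happens infinitely often, the laws of $[\log\bar u]$ under $\nu_i$ accumulate on an $L$-invariant measure on $\mathbb P(V)$. This contradicts Furstenberg's lemma, and proves the first assertion.

So the irregular measures form a compact $Q$-invariant set. If it is nonempty, it carries an ergodic $P$-invariant measure. The barycenter $\mu$ is $PH$-invariant and ergodic, and hence $P$-ergodic by Moore's theorem. Its stabilizer is a proper parabolic subgroup containing $PH$.

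If $l=1$, then $PH=Q$. If $l=2$, then $PH$ is the stabilizer of the flag $\R\subset\R^2$. Type I and the case $l=1$ have then been excluded. So in both cases the stabilizer of $\mu$ is $Q$. By Moore's theorem, the $H$-ergodic components of $\mu$ are those of the second action. Almost all of them are regular by Propositions \ref{P:smooth} and \ref{P:deform}. This is a contradiction.
\end{proof}

Finitely many families cover $\mathcal M$. After passing to a finite-index subgroup, every ergodic $H$-invariant measure is therefore carried by a section. Distinct sections are disjoint, by minimality of $H$ on $Z$. Let $\mathcal Y\subset X$ be their union. By Lemma \ref{L:open}, $\mathcal Y$ is a compact $C^r$ submanifold, and the sections give a $C^r$ product structure $\mathcal Y\cong Z\times N$ with $N=\mathcal M$. The group $Q$ acts diagonally, and $H$ acts trivially on $N$. These objects do not depend on $r$, so they are smooth.

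The $G$-map $G\times_Q\mathcal Y\to X$ is a local diffeomorphism of closed manifolds, hence a finite covering. The pairs of distinct points with the same image form a compact $G$-invariant set. If this set were nonempty, its image in $G/Q\times G/Q$ would meet the diagonal, by proximality. But the covering is injective on each fiber over $G/Q$. Hence
\[
X\cong G\times_Q(Z\times N)\cong Z\times(G\times_QN).
\]
Restricting to the fiber over $e\Gamma$ proves Theorem \ref{T:factor}. \qed

\section{Actions with an invariant measure}

We reduce Theorem \ref{T:main} to Theorem \ref{T:factor} by means of the following statement.

\begin{proposition}\label{P:atomic}
Every ergodic $\Gamma$-invariant measure on $M$ is finitely supported.
\end{proposition}

\subsection{Proof of Proposition \ref{P:atomic}}
Let $\mu$ be the corresponding $G$-invariant measure on $X$. After an outer automorphism, the representation $\pi$ of $G$ in (Z) is trivial or equals $\R^n\oplus\R^{d-n}$. By Proposition \ref{P:finite}, (E) and Weyl symmetry, it suffices to show in the second case that the leafwise measures on $W_F^{[\varepsilon_1]}$ are atomic. Suppose that they are not.

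We construct translations along the leaves, as in \cite{BL,KRH}. We then compare two bounds for a matrix coefficient. The lower bound uses an idea of Furman and Monod \cite{FuM}.

\textbf{Step 1: translations.}
The cocycle $\tau$ acts on $\R^n$ by signs. Let $(\tilde X,\tilde\mu)$ be the measurable double cover that removes them. Choose $a\in A$ with $a_{11}=a_{22}<1$ and all other diagonal entries greater than $1$. By (N), its fiberwise stable manifolds have parametrizations $\Theta_{\tilde x}$ by $\R^2$, normalized by the frame. They are $\SL(2,\R)$-equivariant.

The linear part of a transition map is $a$-invariant. For typical pairs of points, it tends to $\pm1$ along their common returns to a Lusin set. So it equals $\pm1$, and on the double cover the transition maps are translations.

The leafwise measure on $\Theta_{\tilde x}(\R e_1)$ is a Radon measure on $\R$, defined up to scalars. As a function of $\tilde x$ it is $\ker\varepsilon_1$-invariant, hence $G$-invariant. So it is invariant under all dilations and reflections, and it does not depend on $\tilde x$. Being nonatomic, it is also invariant under a nonzero translation. It is therefore Lebesgue measure.

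Thus $T_{se_1}\tilde x=\Theta_{\tilde x}(se_1)$ defines a $\tilde\mu$-preserving flow. It commutes with the lower right $\SL(n-1,\R)$, by (N), and with $u_{12}(s)$. So it commutes with the stabilizer of $e_1$. Put $T_{ge_1}=gT_{e_1}g^{-1}$. For $v\in\R^2$ we have $T_v\tilde x=\Theta_{\tilde x}(v)$, and any two vectors can be moved into $\R^2$. Hence $T_vT_w=T_{v+w}$. We obtain a measure-preserving action of $G\ltimes\R^n$. For $v\ne0$, the points $\tilde x$ and $T_v\tilde x$ have distinct images in the same fiber of $X$.

\textbf{Step 2: an upper bound.}
Two copies of $\R^n$ act on $L^2(\tilde\mu\times_Z\tilde\mu)$. Let $\mathcal K$ be the orthogonal complement of the vectors fixed by the first copy and those fixed by the second. The joint spectral measure on $\mathcal K$ of $C(Z)$ and the two copies is absolutely continuous with respect to a measure
\[
d\vol(z)\,d\theta_z(\xi)\,d\theta_z(\eta),\qquad\theta_z(\{0\})=0.
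\]
Apply Mackey's imprimitivity theorem to the second copy. It shows that $\mathcal K$ is induced from a representation $\mathcal K_0$ of the stabilizer $H'\cong\SL(n-1,\R)\ltimes\R^{n-1}$ of a character $\eta_0\neq0$.

We claim that $\mathcal K_0$ has no nonzero fixed vector. The spectral measure of such a vector in the variables $(z,\xi)$ is finite and $H'$-invariant. So it is carried by $\{\xi\in\R\eta_0\}$, and by (H) it projects to a multiple of $\vol$. By inducing, we get a vector of $\mathcal K$ whose spectral measure is carried by $\{\xi\in\R\eta\}$. Its $(z,\eta)$-marginal is absolutely continuous with respect to $\vol\times\mathrm{Leb}$. This is impossible, since each $\theta_z$ charges only countably many lines through $0$.

It follows that matrix coefficients of $\SO(n-1)$-fixed unit vectors in $\mathcal K_0$ are at most $C\|\ell\|^{-c}$, where $\ell$ is the Levi component. On the $\R^{n-1}$-fixed part this is the estimate of Section \ref{S:unitary}. The complement is induced from the stabilizer of a character. Taking pointwise norms bounds its coefficients by those of $L^2(\R^{n-1})$, to which the same estimate applies.

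Let $g=\mathrm{diag}(e^T,e^T,1,\dots,1,e^{-T},e^{-T})$, with $T\ge1$. An $\SO(n)$-fixed unit vector $\phi\in\mathcal K$ is a radial function of $\eta$ with $\SO(n-1)$-fixed values. Every hyperplane meets both extreme eigenspaces of $g$. So the Levi component of the inducing cocycle has singular value ratio $e^{2T}$ at every $\eta$. The Cauchy--Schwarz inequality along rays gives
\begin{equation}\label{E:upper}
|\langle g\phi,\phi\rangle|\ll e^{-cT}\int_{S^{n-1}}|g\eta|^{-n/2}d\eta\ll Te^{-(2+c)T}.
\end{equation}
For the last step, note that $\{|g\eta|\le t\}$ has measure $\ll e^{-2T}t^2\min(1,t)^{n-4}$, and sum over dyadic $t\in[e^{-T},e^T]$.

\textbf{Step 3: a lower bound.}
Let $B(x,r)$ be the ball in the fiber over $z=p(x)$. Put
\[
\phi_r(x,y)=\mu_z(B(x,r))^{-1/2}\,1_{B(x,r)}(y).
\]
This is an $\SO(n)$-fixed unit vector. We use an elementary inequality, valid for any metric on the fiber. If a set $F$ is covered by $N$ sets of diameter at most $r$, then
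\begin{equation}\label{E:cover}
\int_F\mu_z(B(x,r))^{-1}d\mu_z(x)\le N.
\end{equation}
For either copy of the translations and $v\ne0$, it gives
\[
\langle T_v\phi_r,\phi_r\rangle\ll\tilde\mu\{\dist(y,T_vy)\le2r\}\to0.
\]
By the mean ergodic theorem, the distance from $\phi_r$ to $\mathcal K$ tends to $0$.

With $B=B(x,r)$ and $B'=g^{-1}B(gx,r)$, we have
\[
\langle g\phi_r,\phi_r\rangle=\int\frac{\mu_z(B\cap B')}{\sqrt{\mu_z(B)\mu_z(B')}}\,d\mu(x).
\]
The set $B\cap B'$ is the $r$-ball for the maximum of the fiber metric and its pullback by $g$. On a set of measure $0.9$, the frames at $x$ and $gx$ and their inverses are bounded independently of $T$. For such $x$ and small $r$, the doubles of $B$ and $B'$ are each covered by $O(e^{2T})$ sets of diameter at most $r$ in the maximum metric.

By Fubini's theorem and \eqref{E:cover}, the ratios $\mu_z(B)/\mu_z(B\cap B')$ and $\mu_z(B')/\mu_z(B\cap B')$ have integral $O(e^{2T})$ over this set. Markov's inequality gives
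\[
\liminf_{r\to0}\langle g\phi_r,\phi_r\rangle\gg e^{-2T}.
\]
This contradicts \eqref{E:upper} for large $T$. \qed

\subsection{Proof of Theorem \ref{T:main}}
By Theorem \ref{T:factor} and Proposition \ref{P:atomic}, we may assume that $\alpha$ has periodic points. If the derivative representation at one of them is virtually trivial, then $\alpha(\Gamma)$ is finite by Thurston's stability theorem \cite{Th}, and we take $\rho$ trivial. So by (M) we may assume that it is always virtually the sum of a trivial representation and the standard one or its dual.

\textbf{Step 1: blowing up.}
By Stowe \cite{Sto}, if a finitely generated group $\Gamma'$ fixes $x$ and $H^1(\Gamma',T_xM)=0$, then its fixed set near $x$ is a submanifold tangent to $(T_xM)^{\Gamma'}$. So each periodic point lies on a closed connected submanifold of codimension $n$ that is fixed by a finite-index subgroup. The derivative representation is constant along it, since it is locally rigid by (M). Two such submanifolds are equal or disjoint.

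The ergodic measures carried by the $\Gamma$-orbit of one submanifold form an open set among all ergodic measures. Otherwise, lift an approximating sequence to the blow-up along this orbit. A limit is an invariant measure on the exceptional divisor, which contradicts the absence of invariant measures on $\R\mathbb P^{n-1}$. By compactness and Proposition \ref{P:atomic}, there are only finitely many such submanifolds. Let $F$ be their union, and let $\hat M$ be the projective blow-up of $M$ along $F$.

The action on $\hat M$ has no invariant measure. By Theorem \ref{T:factor}, it agrees with a smooth $G$-action $\rho$ on $\hat M=G\times_QN$ on a finite-index subgroup $\Gamma'$. We may assume that $\Gamma'$ fixes $F$ pointwise and acts on each normal space by the standard representation or its dual.

Let $f:G/Q_1\to\hat M$ be the $\Gamma'$-equivariant inclusion of the exceptional fiber $\mathbb P_x$ over $x\in F$, where $Q_1\supset P$. The map $g\Gamma'\mapsto\rho(g)f(g^{-1}Q_1)$ is $P$-equivariant. By Lemma \ref{L:const} it takes values in $N$. So it is $U$-invariant, and hence constant. Thus $\rho$ preserves $\mathbb P_x$ and acts projectively on it. In particular, $\rho$ descends to a continuous action on $M$, which is smooth off $F$.

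\textbf{Step 2: smoothness along $F$.}
Fix $j$. Let $\mathcal J$ be the space of $j$-jets of functions on $M$ at $x$. By (M) it is a semisimple $\Gamma'$-module, so it is the restriction of a representation $\pi_j$ of $G$. For $y\in\mathbb P_x$, let $i_y:\mathcal J\to\mathcal J_y$ be the pullback to $j$-jets on $\hat M$ at $y$. The map
\[
g\Gamma'\mapsto\rho(g)_*\circ i_{g^{-1}y}\circ\pi_j(g)^{-1}\in\mathrm{Hom}(\mathcal J,\mathcal J_y)
\]
is continuous and equivariant under the stabilizer of $y$. The unipotent radical of this stabilizer acts unipotently, by Lie's theorem. By Lemma \ref{L:const} the map is constant, with value $i_y$.

Let $h\in C^\infty(M)$ and $g\in G$. We have shown that the $j$-jets of $h\circ\rho(g)$ at all points of $\mathbb P_x$ are pulled back from a single jet at $x$. In polar coordinates around $F$, its $j$-th radial Taylor coefficient is therefore a homogeneous polynomial of degree $j$ in the angular variable. It depends smoothly on $x$. By Borel's lemma, $h\circ\rho(g)$ differs from a smooth function on $M$ by a smooth function on $\hat M$ that is flat along the divisor. Such a flat function is smooth on $M$.

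Hence each $\rho(g)$ is a diffeomorphism of $M$. A continuous action of a Lie group by diffeomorphisms is smooth \cite[Ch.~V]{MZ}. This completes the proof. \qed

\begin{thebibliography}{BRHW3}

\bibitem[ABZ]{ABZ} J. An, A. Brown and Z. Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, preprint, 2024.

\bibitem[BFH]{BFH} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

\bibitem[BL]{BL} A. Brown and H. Lee, \emph{Positive entropy actions by higher-rank lattices}, arXiv:2409.05991.

\bibitem[BRHW1]{BRHW1} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).

\bibitem[BRHW2]{BRHW2} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023).

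\bibitem[BRHW3]{BRHW3} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Boundary actions by higher-rank lattices: classification and embedding in low dimensions, local rigidity, smooth factors}, arXiv:2405.16202.

\bibitem[DK]{DK} D. Damjanovi\'c and A. Katok, \emph{Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions}, Discrete Contin. Dyn. Syst. 13 (2005).

\bibitem[FM1]{FM1} D. Fisher and G. Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII, 2003.

\bibitem[FM2]{FM2} D. Fisher and G. Margulis, \emph{Almost isometric actions, property (T), and local rigidity}, Invent. Math. 162 (2005).

\bibitem[FMe]{FMe} D. Fisher and K. Melnick, \emph{Smooth and analytic actions of $\SL(n,\R)$ and $\SL(n,\Z)$ on closed $n$-dimensional manifolds}, arXiv:2210.09516.

\bibitem[FuM]{FuM} A. Furman and N. Monod, \emph{Product groups acting on manifolds}, Duke Math. J. 148 (2009).

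\bibitem[GW]{GW} E. Glasner and B. Weiss, \emph{Kazhdan's property T and the geometry of the collection of invariant measures}, Geom. Funct. Anal. 7 (1997).

\bibitem[HT]{HT} R. Howe and E.-C. Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[KaS]{KaS} B. Kalinin and V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).

\bibitem[KRH]{KRH} A. Katok and F. Rodriguez Hertz, \emph{Arithmeticity and topology of smooth actions of higher rank abelian groups}, J. Mod. Dyn. 10 (2016).

\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{Subelliptic estimates of polynomial differential operators and applications to rigidity of abelian actions}, Math. Res. Lett. 1 (1994).

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. 171 (1996).

\bibitem[LM]{LM} H. Lee and N. Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.

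\bibitem[LT]{LT} F.-C. Liu and W.-S. Tai, \emph{Approximate Taylor polynomials and differentiation of functions}, Topol. Methods Nonlinear Anal. 3 (1994).

\bibitem[Man]{Man} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[Mar]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mi]{Mi} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton University Press, 1971.

\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[Mo]{Mo} S. Mozes, \emph{Epimorphic subgroups and invariant measures}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[NZ]{NZ} A. Nevo and R. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups}, Ann. of Math. 156 (2002).

\bibitem[RHW]{RHW} F. Rodriguez Hertz and Z. Wang, \emph{Real-analytic actions of lattices in $\SL(n,\R)$ on compact $n$-manifolds}, arXiv:2611.27055.

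\bibitem[RW]{RW} D. Ruelle and A. Wilkinson, \emph{Absolutely singular dynamical foliations}, Comm. Math. Phys. 219 (2001).

\bibitem[Sto]{Sto} D. Stowe, \emph{The stationary set of a group action}, Proc. Amer. Math. Soc. 79 (1980).

\bibitem[Stu]{Stu} G. Stuck, \emph{Minimal actions of semisimple groups}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[Th]{Th} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).

\end{thebibliography}

\end{document}
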